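\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,mathrsfs,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Rem}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kc}{\mathbb{K}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcS}{\mathcal{S}}
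\newcommand{\mcT}{\mathcal{T}}
\newcommand{\msI}{\mathscr{I}}
\newcommand{\msU}{\mathscr{U}}
\newcommand{\msR}{\mathscr{R}}
\newcommand{\full}{\mathrm{max}}
\newcommand{\red}{\mathrm{red}}

\title{Quantum real forms and the Baum--Connes conjecture for $q$-deformed compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a simply connected compact Lie group, let $0<q<1$, and let $\Gamma$ be the discrete quantum group dual to $U_q$. We prove that $\Gamma$ satisfies the Baum--Connes conjecture with arbitrary coefficients. We also prove that the strong Baum--Connes conjecture fails for $\Gamma$ as soon as $U$ has a simple factor of rank at least two. Since $\Gamma$ is amenable and torsion-free, the Higson--Kasparov theorem does not extend to discrete quantum groups. The obstruction lies in the $K$-theory of the Drinfeld double coideal which quantizes the split real form.
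\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be a countable torsion-free group. Following Meyer and Nest \cite{MN06}, the Baum--Connes conjecture with coefficients and its strong form can be stated as follows, with $C$ ranging over the separable $\Gamma$-C$^*$-algebras:
\begin{align}
C\cong 0 \textrm{ in } KK \quad&\Longrightarrow\quad K_*(C\rtimes_{\red}\Gamma)=0, \tag{BC}\\
C\cong 0 \textrm{ in } KK \quad&\Longrightarrow\quad C\cong 0 \textrm{ in } KK^{\Gamma}. \tag{SBC}
\end{align}
By the theorem of Higson and Kasparov \cite{HK01}, both hold when $\Gamma$ is amenable.

The two statements also make sense for torsion-free discrete quantum groups \cite{Mey08}. The basic examples are the duals $\Gamma=\widehat{U_q}$ of the $q$-deformations of connected, simply connected compact Lie groups $U$. They are amenable \cite{NT13} and torsion-free \cite{Gof12}. Property (SBC) was proved for $q=1$ by Meyer and Nest \cite{MN07}, and for $SU_q(2)$ by Voigt \cite{Voi11}. For $SU_q(3)$, Voigt and Yuncken \cite{VY15} obtained the conjecture with trivial coefficients. As far as we know, (BC) and (SBC) have remained open for $q\neq 1$ and every simple $U$ of rank at least two. We decide both questions. Throughout, $0<q<1$.

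\begin{TheoremA}
The dual of $U_q$ satisfies \textup{(BC)}, for every $U$.
\end{TheoremA}

\begin{TheoremB}
If $U$ has a simple factor of rank at least two, the dual of $U_q$ does not satisfy \textup{(SBC)}.
\end{TheoremB}

Together with Voigt's theorem, this shows that for simple $U$ the strong conjecture holds precisely when $U=SU(2)$. The dual of $SU_q(3)$ is thus an amenable, torsion-free discrete quantum group for which the conclusion of the Higson--Kasparov theorem is false.

Theorem B concerns a compact quantum group, but its proof goes through a non-compact real form. De Commer and Dzokou Talla \cite{DCDz24a} quantized $SL(2,\R)$ as the Drinfeld double of two orthogonal coideals. In \cite{DCDz24b,DC24} this was developed into a quantization of the group C$^*$-algebra of any real semisimple algebraic group. We regard this C$^*$-algebra as the crossed product of a quantum symmetric space $C_q(K\backslash U)$ by the coideal which quantizes $K$. Such a crossed product can be formed for any $U_q$-C$^*$-algebra, and it has a full and a reduced version. Both are functorial on $KK^{U_q}$, and (SBC) would force them to have the same $K$-theory. For split real forms of higher rank, a Kazhdan projection prevents this.

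That Kazhdan projections obstruct $K$-amenability is classical \cite{Cun83}. Arano \cite{Ara17} proved property (T) for the Drinfeld double of $U_q$ in higher rank. That double is, however, attached to a coideal for two copies of $U_q$ (see \cite{DC24}), which is why we need real forms. To construct the projection we adapt the classical route to the vanishing of first cohomology, which passes through the Mautner phenomenon and the asymptotics of matrix coefficients \cite{HM79,BW00}. The estimate that we need comes from Letzter's identification of quantum zonal spherical functions with Macdonald polynomials \cite{Let04}.

The proof of Theorem A is independent of this. The methods of \cite{Voi11,VY15} go back to Atiyah's use of the Dolbeault operator \cite{Ati68}, and require equivariant Fredholm modules on the quantum flag manifold. We avoid these by using Berezin--Toeplitz quantization, which is equivariant and asymptotically multiplicative. Berezin transforms on quantum flag manifolds were used earlier to compute Poisson boundaries \cite{INT06}.

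The paper is arranged as follows. In the \emph{first section}, we define crossed products by coideals and show that they give a homological functor on $KK^{U_q}$. In the \emph{second section}, we construct the Kazhdan projection. In the \emph{third section}, we prove Theorems B and A. The \emph{fourth section} lists some questions which we leave open.

\section{Crossed products by coideals}

\subsection{The compact quantum group $U_q$}

We refer to \cite{KS97,NT13} for the material of this subsection. Let $\mfu$ be the Lie algebra of $U$ and $\mfg$ its complexification. Fix a maximal torus $T$, with Weyl group $W$, weight lattice $P$ and root lattice $Q$. We write $\alpha_r$ for the simple roots, $\omega_r$ for the fundamental weights and $\rho=\sum_r\omega_r$. The invariant form is scaled so that $(\alpha_r,\alpha_r)\in 2\Z$, and $q_r=q^{(\alpha_r,\alpha_r)/2}$.

The Hopf $*$-algebra $U_q(\mfu)$ is generated by $E_r,F_r,K_r^{\pm1}$, subject to the Serre relations and
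\[
K_rE_s=q^{(\alpha_r,\alpha_s)}E_sK_r,\qquad K_rF_s=q^{-(\alpha_r,\alpha_s)}F_sK_r,\qquad [E_r,F_s]=\delta_{rs}\frac{K_r-K_r^{-1}}{q_r-q_r^{-1}}.
\]
The $K_r$ are self-adjoint and grouplike, and
\[
\Delta(E_r)=E_r\otimes1+K_r\otimes E_r,\qquad \Delta(F_r)=F_r\otimes K_r^{-1}+1\otimes F_r,\qquad E_r^*=F_rK_r.
\]
For $\lambda\in P^+$, let $V_\lambda$ be the irreducible unitary module with unit highest weight vector $\xi_\lambda$. Inner products are linear in the second variable.

The Hopf $*$-algebra $\mcO=\mcO_q(U)$ is spanned by the matrix coefficients $u(v,w)=\langle v,\cdot\,w\rangle$. Its linear dual is $\msU=\prod_\lambda\End(V_\lambda)$. For $x\in\msU$ and $a\in\mcO$ we put
\[
x\rhd u(v,w)=u(v,xw),\qquad x\lhd a=x(a\,\cdot).
\]
By coamenability, $\mcO$ has a C$^*$-completion $A=C(U_q)$ on which the counit $\varepsilon$ is bounded and the Haar state $h$ is faithful. We write $L^2$ for the GNS space of $h$. The action $\rhd$ is a $*$-representation on $\mcO\subseteq L^2$.

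Let $(e_j)$ be an orthonormal weight basis of some $V_\mu$. With $u_{jk}=u(e_j,e_k)$ and $\kappa_j=q^{2(\rho,\wt e_j)}$, one has
\begin{equation}\label{EqUnit}
\sum_j u_{jk}^*u_{jk}=1,\qquad \sum_k\kappa_k u_{jk}^*u_{jk}=\kappa_j,\qquad h(u_{jk}^*u_{jk})=\frac{\kappa_j}{\sum_l\kappa_l}.
\end{equation}
For the corepresentation matrices $u,u'$ of two modules, and for a weight vector $w$, the universal $R$-matrix satisfies
\begin{equation}\label{EqRTT}
\msR_{12}u_{13}u'_{23}=u'_{23}u_{13}\msR_{12},\qquad \msR^*=\msR_{21},\qquad \msR(\xi_\lambda\otimes w)=q^{-(\lambda,\wt w)}\xi_\lambda\otimes w.
\end{equation}

By a \emph{$U_q$-algebra} we mean a separable C$^*$-algebra $D$ with a continuous right coaction $\delta:D\to D\otimes A$. Its spectral subspaces span a dense $*$-subalgebra $D_0$, on which we write $\delta(d)=d_{(0)}\otimes d_{(1)}\in D_0\otimes\mcO$.

We use the following facts from \cite[Section 4]{NV10}. The category $KK^{U_q}$ is triangulated by the mapping cone triangles, and countable direct sums are coproducts in it. A functor from $U_q$-algebras to an additive category factors through $KK^{U_q}$ if it is homotopy invariant, split exact and stable. Stability means that it inverts the inclusions $D\otimes\Kc(\mcH_1)\to D\otimes\Kc(\mcH_1\oplus\mcH_2)$, for non-zero separable unitary representations $\mcH_1,\mcH_2$ of $U_q$.

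\subsection{Full and reduced crossed products}

Let $I\subseteq U_q(\mfu)$ be a unital left coideal $*$-subalgebra. We recall some facts from \cite{DCDz24b}. The closure $\msI$ of $I$ in $\msU$ is a direct product of matrix algebras. We write $\mcI\subseteq\msI$ for their algebraic direct sum. Both $\msI$ and $\mcI$ are stable under $\lhd\,\mcO$.

For a $U_q$-algebra $D$, the smash product $D_0\otimes\msU$ is a $*$-algebra with interchange relations
\begin{equation}\label{EqCov}
xd=d_{(0)}(x\lhd d_{(1)}),\qquad dx=(x\lhd S^{-1}(d_{(1)}))d_{(0)}.
\end{equation}
It therefore contains $D_0\rtimes\mcI:=D_0\mcI=\mcI D_0$ as a $*$-subalgebra.

\begin{Def}
A \emph{covariant representation} of $D$ consists of a $*$-representation $\pi$ of $D$ and a non-degenerate $*$-representation $\theta$ of $\mcI$ on the same Hilbert space, which satisfy \eqref{EqCov}. We let $\Phi_{\full}(D)$ be the completion of $D_0\rtimes\mcI$ with respect to all covariant representations. We let $\Phi_{\red}(D)$ be the closed linear span of $\delta(D)(1\otimes\mcI)$ in $D\otimes B(L^2)$, where $\mcI$ acts on $L^2$ by $\rhd$. Finally, we put
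\[
N(D)=\Ker\big(\Phi_{\full}(D)\to\Phi_{\red}(D)\big).
\]
\end{Def}

All three constructions are functorial for equivariant $*$-homomorphisms. If $D_0$ is the orthogonal coideal $I^{\perp}$, then $D_0\rtimes\mcI$ is the Drinfeld double coideal of \cite{DCDz24a,DCDz24b}. Closely related universal C$^*$-algebras govern the equivariant correspondences of De Commer and De Ro \cite{DCDR24}.

\begin{Prop}\label{PropFunctor}
The $U_q$-algebras $D$ with $K_*(N(D))=0$ form a localizing subcategory of $KK^{U_q}$. It contains all algebras with trivial coaction.
\end{Prop}

\begin{proof}
For a trivial coaction, both crossed products equal $D\otimes C^*(\mcI)$, so $N(D)=0$. Now let $\Phi$ be either crossed product. It commutes with direct sums, and with tensoring by a commutative C$^*$-algebra with trivial coaction. In particular, it preserves homotopies. Note also that $\Phi_{\red}$ preserves injections.

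\emph{Extensions.} Let $J\subseteq D$ be an invariant ideal, and let $(\pi,\theta)$ be a covariant representation of $J$. By \eqref{EqCov}, the essential subspace of $\pi$ is $\theta$-invariant. On this subspace $\pi$ extends to $D$. The extension is covariant, as one checks on vectors $\pi(j)\eta$ using $(x\lhd a)\lhd b=x\lhd ab$. Hence $\Phi_{\full}(J)$ is an ideal of $\Phi_{\full}(D)$. The representations of the quotient come from the covariant representations of $D$ which vanish on $J$. So $\Phi_{\full}$ is exact.

Suppose that the quotient map $f:D\to D/J$ has an equivariant multiplicative section $s$. Then $\Ker\Phi_{\red}(f)$ is the range of $\id-\Phi_{\red}(sf)$, which is $\Phi_{\red}(J)$. So $\Phi_{\red}$ is split exact.

\emph{Mapping cones.} For $f:D\to D'$, the natural map $\Phi(\Cone f)\to\Cone\Phi(f)$ is surjective. For $\Phi_{\full}$ it is injective by exactness. For $\Phi_{\red}$ it is injective since $\Cone f\subseteq D\oplus C([0,1],D')$.

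\emph{Corners.} Let $e\in M(D)$ be a full invariant projection. It commutes with $\mcI$ and defines a full projection in $M(\Phi(D))$. We claim that $\Phi(eDe)=e\Phi(D)e$. For $\Phi_{\red}$ this is clear. For $\Phi_{\full}$, let $(\pi,\theta)$ be a covariant representation of $eDe$ on $\mcH$. Give $D_0e\otimes\theta(\mcI)\mcH$ the positive semidefinite form of Rieffel induction,
\[
\langle d'\otimes\eta',d\otimes\eta\rangle=\langle\eta',\pi(d'^*d)\eta\rangle.
\]
Left multiplication defines a representation of $D$ on the completion. Let $\mcI$ act by the tensor product action
\[
x(d\otimes\eta)=d_{(0)}\otimes\theta(x\lhd d_{(1)})\eta.
\]
This action is non-degenerate and satisfies \eqref{EqCov}. It is $*$-preserving, because
\[
\langle d'\otimes\eta',x(d\otimes\eta)\rangle=\langle\eta',(\pi\times\theta)(d'^*xd)\eta\rangle.
\]
We obtain a covariant representation of $D$ whose compression by $e$ is the essential part of $(\pi,\theta)$. This proves the claim.

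Passing to kernels, $N$ preserves homotopies, split extensions, mapping cones, direct sums and inclusions of full corners. Hence $K_*\circ N$ factors through a homological functor on $KK^{U_q}$ which commutes with countable direct sums. The kernel of such a functor is localizing.
\end{proof}

\section{The Drinfeld double of the split coideal}

In this section $\mfg$ is simple, and $I$ is generated by the self-adjoint elements
\[
b_r=iq_r^{-1/2}(E_r-F_rK_r),\qquad \Delta(b_r)=b_r\otimes1+K_r\otimes b_r.
\]
This is Letzter's quantization of the maximal compact subalgebra of the split real form of $\mfg$. In rank one, $b_r$ is the element $iB_0$ of \cite{DCDz24a}. We put
\[
\mcB=I^{\perp}=\mathrm{span}\{u(v,w)\mid b_rv=0\textrm{ for all }r\}.
\]
This is a right coideal $*$-subalgebra of $\mcO$ \cite[Lemma 1.2]{DCDz24a}, so its closure $B=C_q(K\backslash U)$ in $A$ is a $U_q$-algebra. By definition,
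\begin{equation}\label{EqEps}
\varepsilon(x\rhd b)=\varepsilon(x)\varepsilon(b),\qquad x\in\msI,\ b\in\mcB.
\end{equation}
Hence the two counits form a covariant representation. It gives a character $\varepsilon$ of $\Phi_{\full}(B)$.

\subsection{Spherical vectors}

The following theorem is due to Letzter \cite{Let03,Let04}. For Macdonald polynomials, see \cite{Mac00}. For a root $\alpha$ we write $q_\alpha=q^{(\alpha,\alpha)/2}$.

\begin{Theorem}\label{TheoLetzter}
The module $V_\lambda$ has a non-zero $I$-fixed vector if and only if $\lambda\in2P^+$. In that case there is a unique $I$-fixed vector $v_\lambda$ with $\langle v_\lambda,\xi_\lambda\rangle=1$. It has the form $v_\lambda=\sum_{\beta\in2Q^+}v_\lambda^\beta$ with $v_\lambda^\beta$ of weight $\lambda-\beta$, and
\[
M_\lambda=\sum_\beta q^{-(\rho,\beta)}\|v_\lambda^\beta\|^2e^{\lambda-\beta}
\]
is the monic Macdonald polynomial for the weight function $|\Upsilon|^2$ on $T$, where
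\[
\Upsilon=\prod_{\alpha>0}\frac{(e^{-2\alpha};q_\alpha^4)_\infty}{(q_\alpha^2e^{-2\alpha};q_\alpha^4)_\infty}.
\]
That is, $M_\lambda$ differs from the $W$-orbit sum $m_\lambda$ by a combination of orbit sums $m_\mu$ with $\mu\in 2P^+$ and $0\neq\lambda-\mu\in2Q^+$, and it is orthogonal to these $m_\mu$ in $L^2(T,|\Upsilon|^2dt)$.
\end{Theorem}

\begin{Rem}
Letzter works with an indeterminate $q$, and with a family of coideals that differ from $I$ by torus automorphisms. Let us explain the passage to the statement above.

A change of coideal translates all spherical functions by one and the same element of the complex torus. The translation is determined by $W$-invariance, which forces the coefficient of $e^{2\omega_r-2\alpha_r}$ in $M_{2\omega_r}$ to be $1$. In rank one the spherical vector is proportional to $(q_r^{-1/2},0,q_r^{1/2})$, see \cite[Section 2.1]{DCDz24a}. So $\|v_{2\omega_r}^{2\alpha_r}\|^2=q_r^2=q^{(\rho,2\alpha_r)}$, which gives the factor $q^{-(\rho,\beta)}$.

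For each $q\in(0,1)$ we have $V_\lambda=I\xi_\lambda$, so a fixed vector orthogonal to $\xi_\lambda$ is zero. This gives uniqueness. It also shows that the generic $v_\lambda$ has no pole at $q$, so that it specializes. Finally, a fixed vector can only exist if $b_r$ has a kernel on the $r$-string through $\xi_\lambda$, which forces $(\lambda,\alpha_r^\vee)$ to be even.
\end{Rem}

\begin{Cor}\label{CorBound}
There is a constant $C$ such that $\|v_\lambda^\beta\|\leq Cq^{(\rho,\beta)/4}$ for all $\lambda$ and $\beta$.
\end{Cor}

\begin{proof}
By orthogonality, $\|M_\lambda\Upsilon\|_2\leq\|m_\lambda\Upsilon\|_2\leq|W|\,\|\Upsilon\|_\infty$. So $e^{-\lambda}M_\lambda\Upsilon$ is a power series in the variables $e^{-2\alpha_r}$ whose coefficients are bounded independently of $\lambda$. The power series $\Upsilon^{-1}$ converges on the open unit polydisc. Hence the functions $e^{-\lambda}M_\lambda$ are uniformly bounded on each smaller polydisc. Cauchy's estimates give $q^{-(\rho,\beta)}\|v_\lambda^\beta\|^2\leq C^2q^{-(\rho,\beta)/2}$.
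\end{proof}

Put $c_\lambda=u(v_\lambda,\xi_\lambda)$ for $\lambda\in2P^+$. This is the only highest weight vector of weight $\lambda$ in $(\mcB,\rhd)$ with counit $1$. From this and Corollary \ref{CorBound} we get
\begin{equation}\label{EqSemigroup}
c_\lambda c_\mu=c_{\lambda+\mu},\qquad \sup_\lambda\|c_\lambda\|\leq\sup_\lambda\|v_\lambda\|<\infty.
\end{equation}

Let $S_r\subseteq V_{2\omega_r}$ be the three-dimensional $r$-string through $\xi=\xi_{2\omega_r}$. It has the weight basis
\[
\xi,\qquad \xi'=b_r\xi,\qquad \xi''=\xi-\|\xi'\|^{-2}b_r\xi'.
\]
Let $c_r,z_r,y_r$ be the images of these vectors under $w\mapsto u(v_{2\omega_r},w)$. Thus $c_r=c_{2\omega_r}$, and by \eqref{EqEps}
\begin{equation}\label{EqString}
b_r\rhd c_r=z_r,\qquad b_r\rhd z_r=\|\xi'\|^2(c_r-y_r),\qquad \varepsilon(z_r)=0,\qquad\varepsilon(y_r)=1.
\end{equation}
In rank one these three elements are multiples of the generators of the equatorial Podle\'s sphere. The next lemma replaces the equation of the sphere. Put
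\[
\mu_r=4\omega_r-2\alpha_r=\sum_{s\neq r}2|(\alpha_r,\alpha_s^\vee)|\,\omega_s.
\]

\begin{Lem}\label{LemDet}
There are scalars $t_1,t_2,t_3$ with $t_1+t_3=1$ such that $c_{\mu_r}=t_1c_ry_r+t_2z_r^2+t_3y_rc_r$.
\end{Lem}

\begin{proof}
The vector $\xi\otimes F_r^2\xi-q_r^2F_r\xi\otimes F_r\xi+q_r^2F_r^2\xi\otimes\xi$ is annihilated by $E_r$, and trivially by the other $E_s$. It is a multiple of $t_1\xi\otimes\xi''+t_2\xi'\otimes\xi'+t_3\xi''\otimes\xi$ with $t_1=(1+q_r^2)^{-1}$ and $t_3=q_r^2t_1$. The corresponding element of $\mcB$ is a highest weight vector of weight $\mu_r$ with counit $1$.
\end{proof}

\subsection{Eigenvectors of the elements $c_r$}

\begin{Lem}\label{LemLevi}
Let $\eta$ be a vector in a unital representation of $A$ or of $B$, and suppose that $c_r\eta=\sigma\eta$ with $|\sigma|=1$. Then
\[
c_r^*\eta=\overline{\sigma}\eta,\qquad z_r\eta=z_r^*\eta=0.
\]
In a multiple of the representation of $A$ on $L^2$, such a vector $\eta$ is zero.
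\end{Lem}

\begin{proof}
The hypothesis and the displayed conclusions can be expressed in terms of the positive functional $\langle\eta,\cdot\,\eta\rangle$, which extends from $B$ to $A$. So we may work in a representation of $A$.

Put $\lambda=2\omega_r$. Choose an orthonormal basis $e_j$ of $V_\lambda$, of weights $\lambda-\beta_j$, with $e_0=\xi_\lambda$. Write $a_j=u(e_j,\xi_\lambda)$ and $a=a_0$. By \eqref{EqUnit} and \eqref{EqRTT},
\[
\sum_ja_j^*a_j=1,\qquad aa_j=q^{(\lambda,\beta_j)}a_ja,
\]
and $(\lambda,\beta_j)\geq1$ for $j\neq0$. Moreover $a_ja^n\eta\to0$ for $j\neq0$, since
\[
\sum_{j\neq0}\|a_ja^n\eta\|^2=\|a^n\eta\|^2-\|a^{n+1}\eta\|^2.
\]

We first show that $c_r^n\eta-a^n\eta\to0$. We have
\[
c_r^n-a^n=\sum_{\beta\neq0}u(v_{n\lambda}^\beta,\xi_{n\lambda}).
\]
By Corollary \ref{CorBound} this series converges uniformly in $n$, so it suffices to treat a single $\beta$. Embedding $V_{n\lambda}$ in $V_\lambda^{\otimes n}$, we find
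\[
\|u(v_{n\lambda}^\beta,\xi_{n\lambda})\eta\|^2\leq C^2\sum_{\beta_{j_1}+\dots+\beta_{j_n}=\beta}\|a_{j_1}\cdots a_{j_n}\eta\|^2.
\]
Each word on the right has the form $a^{n_1}a_{l_1}\cdots a^{n_k}a_{l_k}a^{n_{k+1}}$, where $k\geq1$ and the $l_i$ are non-zero. There are only finitely many possibilities for $(l_1,\dots,l_k)$. Moving all the factors $a$ to the right, we bound the corresponding term by $q^{2(n_1+\dots+n_k)}\|a_{l_k}a^{n-k}\eta\|^2$. The sum over $n_1,\dots,n_k$ tends to zero as $n\to\infty$.

It follows that $\sigma^{-n}a^n\eta\to\eta$. Hence $a\eta=\sigma\eta$, and so $a_j\eta=0$ for $j\neq0$. By \eqref{EqUnit} we have $h(a^{*n}a^n)\leq q^{2n(\rho,\lambda)}\to0$. As $h$ is faithful on $L^\infty(U_q)$, the decreasing sequence $a^{*n}a^n$ tends strongly to zero on $L^2$. This proves the last assertion.

Now let $u'_{jk}$ be the coefficients of any irreducible module in an orthonormal weight basis $(e'_j)$, and put $\ell_j=(\lambda,\wt e'_j)$. Apply the relation $u_{13}u'_{23}\msR_{12}^{-1}=\msR_{12}^{-1}u'_{23}u_{13}$ to $\xi_\lambda\otimes e_k'\otimes\eta$, and pair with $\xi_\lambda\otimes e'_j$. This gives
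\[
a\,u'_{jk}\eta=\sigma q^{\ell_j-\ell_k}u'_{jk}\eta.
\]
As $\|a\|\leq1$, the numbers $n_{jk}=\kappa_k\|u'_{jk}\eta\|^2$ vanish for $\ell_j<\ell_k$. By \eqref{EqUnit}, the $j$-th row and the $j$-th column of $(n_{jk})$ have the same sum. So $\sum_{j,k}(\ell_j-\ell_k)n_{jk}=0$. Hence $u'_{jk}\eta=0$ whenever $\ell_j\neq\ell_k$. The same then holds for $(u'_{jk})^*$, which is a coefficient of the dual module with the opposite weights.

Since $v_\lambda$ has its weights in $\lambda-2Q^+$, both $c_r-a$ and $z_r$ are sums of coefficients of this kind. Finally, $a^*\eta=\overline\sigma\eta$ because $a$ is a contraction.
\end{proof}

Now let $\mcH$ carry a unital covariant representation of $B$. We drop $\pi$ and $\theta$ from the notation. The dense subspace $\mcI\mcH$ is a module over $\mcB$ and over $\msI$, and \eqref{EqCov} holds on it for all $x\in\msI$, see \cite{DC24}. For $x=b_r$ this reads
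\begin{equation}\label{EqBr}
b_r\,d=(b_r\rhd d)+(K_r\rhd d)\,b_r,\qquad d\in\mcB.
\end{equation}
Write $[m]=(q_r^{-m}-q_r^m)/(q_r^{-1}-q_r)$. By \cite[Theorem 2.1]{DCDz24a}, the eigenvalues of $b_r+[m]K_r$ on the module of spin $n/2$ are $[m+n],[m+n-2],\dots,[m-n]$. In particular, $\mcH$ is the orthogonal sum of the eigenspaces of $b_r$ for the eigenvalues $[m]$, $m\in\Z$. Let $p_m$ be the corresponding projections.

The next lemma is our version of the Mautner phenomenon.

\begin{Lem}\label{LemMautner}
If $c_r\eta=\sigma\eta$ with $|\sigma|=1$, then $\eta\in\Ker b_r$ and $c_{\mu_r}\eta=\sigma^2\eta$.
\end{Lem}

\begin{proof}
For $\zeta\in p_n\mcI\mcH$ and $w\in S_r$, relation \eqref{EqBr} gives
\[
b_r\,u(v_{2\omega_r},w)\zeta=u(v_{2\omega_r},(b_r+[n]K_r)w)\zeta.
\]
So $p_mc_rp_n=0$ unless $m-n\in\{0,\pm2\}$, as in \cite[Section 3.1]{DCDz24a}. Relation \eqref{EqBr} also gives
\[
p_mz_rp_n=([m]-q_r^2[n])\,p_mc_rp_n.
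\]
Put $w_{mn}=\overline\sigma\langle p_m\eta,c_rp_n\eta\rangle$. Since $c_r\eta=\sigma\eta$ and, by Lemma \ref{LemLevi}, $c_r^*\eta=\overline\sigma\eta$, we have
\[
\sum_nw_{mn}=\|p_m\eta\|^2=\sum_nw_{nm}.
\]
Therefore $w_{m,m+2}-w_{m+2,m}$ depends only on the parity of $m$. It tends to zero as $m\to\infty$, so the matrix $(w_{mn})$ is symmetric.

Put $s_m=\sum_n[n]w_{mn}$. The identities $z_r\eta=0$ and $z_r^*\eta=0$ give respectively
\[
[m]\,\|p_m\eta\|^2=q_r^2s_m,\qquad s_m=q_r^2[m]\,\|p_m\eta\|^2.
\]
As $q_r\neq1$, we conclude that $p_m\eta=0$ for $m\neq0$.

Since $K_r\rhd z_r=z_r$, relation \eqref{EqBr} now gives $p_m(b_r\rhd z_r)\eta=[m]\,p_mz_r\eta=0$ for all $m$. So $y_r\eta=c_r\eta$ by \eqref{EqString}, and Lemma \ref{LemDet} gives $c_{\mu_r}\eta=\sigma^2\eta$.
\end{proof}

\begin{Cor}\label{CorHM}
Assume that $\mfg$ has rank at least two, and fix $r$. If $c_s\eta=\eta$ for all $s\neq r$, then $\eta$ is $I$-fixed.
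\end{Cor}

\begin{proof}
By Lemma \ref{LemMautner}, $\eta\in\Ker b_s$ for $s\neq r$. Choose $s$ adjacent to $r$ in the Dynkin diagram. The identity $c_{\mu_s}\eta=\eta$ and \eqref{EqSemigroup} give $c_r^k\eta=\eta$, where $k=|(\alpha_s,\alpha_r^\vee)|\geq1$. So $\eta$ is a sum of eigenvectors of $c_r$ whose eigenvalues are roots of unity. By Lemma \ref{LemMautner} again, $\eta\in\Ker b_r$.
\end{proof}

\subsection{The Kazhdan projection}

Let $p\in\mcI$ be the projection onto the $I$-fixed vectors. By \eqref{EqCov},
\[
xbp=(x\rhd b)p,\qquad x\in\mcI,\ b\in\mcB.
\]
So $b\mapsto bp$ identifies the algebra $\mcS=p\rhd\mcB$ with $p(\mcB\rtimes\mcI)p$. The $u(v_\lambda,v_\lambda)$ form a basis of $\mcS$. By Theorem \ref{TheoLetzter}, restriction to the torus followed by a translation identifies $\mcS$ with $\C[2P]^W$. Under this identification, $\varepsilon$ is the evaluation at the point $\mu\mapsto q^{-(\rho,\mu)}$, which has trivial stabilizer in $W$.

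We draw two conclusions. First, $p\Phi_{\full}(B)p$ is a commutative unital C$^*$-algebra, whose spectrum $\Omega$ is a compact set of characters of $\mcS$. Second, the characters of $\mcS$ near $\varepsilon$ are parametrized homeomorphically by the evaluations at $\exp(H)$, for $H$ near zero in the Cartan subalgebra of $\mfg$.

\begin{Prop}\label{PropIsolated}
If $\mfg$ has rank at least two, $\varepsilon$ is an isolated point of $\Omega$.
\end{Prop}

\begin{proof}
Suppose not. Then there are $\chi_n\in\Omega$ with parameters $H_n\neq0$ such that $H_n\to0$ and $H_n/\|H_n\|\to H\neq0$. The functionals
\[
\varphi_n(b)=\chi_n(pbp)=(p\rhd b)(\exp H_n)
\]
extend to states on $B$. By \eqref{EqEps} the limit
\[
\psi(b)=\lim_n\frac{\varphi_n(b)-\varepsilon(b)}{\|H_n\|},\qquad b\in\mcB,
\]
exists, and $\psi(x\rhd b)=\varepsilon(x)\psi(b)$ for $x\in\msI$. Since $p\rhd c_\lambda=\|v_\lambda\|^{-2}u(v_\lambda,v_\lambda)$, we have
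\begin{equation}\label{EqLinear}
\psi(c_\lambda)=\lambda(H)+g(\lambda),\qquad g(\lambda)=-\|v_\lambda\|^{-2}\sum_\beta\|v_\lambda^\beta\|^2\beta(H).
\end{equation}
The function $g$ is bounded, by Corollary \ref{CorBound}.

The space $\mcB_+=\mcB\cap\Ker\varepsilon$ is stable under left multiplication by $\mcB$ and under $\mcI\,\rhd$, and these actions satisfy \eqref{EqCov}. Each form $\varphi_n(a^*b)=\chi_n(pa^*bp)$ on $\mcB_+$ is positive semidefinite and $*$-invariant for both actions. For each of them, $b\in\mcB$ acts with norm at most $\|b\|$. The same then holds for the form $\psi(a^*b)$. Its Hausdorff completion $\mcH$ therefore carries a covariant representation of $B$.

If $b\in\mcS\cap\mcB_+$, then $bp=pbp$, so
\[
\varphi_n(b^*b)=|\chi_n(pbp)|^2=O(\|H_n\|^2)
\]
and $\psi(b^*b)=0$. Hence $\mcH$ has no non-zero $I$-fixed vector.

Fix $r$. Let $\Lambda$ be the monoid generated by the $2\omega_s$ with $s\neq r$, and let $\mathfrak m$ be an invariant mean on $\Lambda$. For $\zeta\in\mcH$, the vectors $c_\lambda\zeta$ are bounded by \eqref{EqSemigroup}. Their weak mean over $\Lambda$ is fixed by all $c_s$ with $s\neq r$, so it vanishes by Corollary \ref{CorHM}. In other words,
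\begin{equation}\label{EqMean}
\mathfrak m\big(\lambda\mapsto\psi(a\,c_\lambda\,b)\big)=0,\qquad a,b\in\mcB_+.
\end{equation}

Put $G(l)=\mathfrak m(\lambda\mapsto g(\lambda+2l\omega_r))$ for integers $l\geq0$. Taking $a=c_r-1$ and $b=c_r^l(c_r-1)$ in \eqref{EqMean}, we get
\[
G(l+2)-2G(l+1)+G(l)=0.
\]
As $G$ is bounded, it is constant.

For $\lambda\in\Lambda$, the element $c_\lambda$ is fixed by $K_r\rhd$ and annihilated by $E_r\rhd$ and $F_r\rhd$. It commutes with $c_r$. Applying $F_r\rhd$ twice, we see that it also commutes with $z_r$ and $y_r$. Moreover, $c_\lambda(b_r\rhd z_r)=b_r\rhd(c_\lambda z_r)$ is annihilated by $\psi$. So \eqref{EqString} gives
\[
\psi(c_\lambda y_r)=\psi(c_\lambda c_r).
\]
Now write Lemma \ref{LemDet} as
\[
c_{\mu_r}-c_r-y_r+1=t_1(c_r-1)(y_r-1)+t_2z_r^2+t_3(y_r-1)(c_r-1).
\]
Multiply by $c_\lambda$, apply $\psi$ and take the mean. The right hand side gives zero by \eqref{EqMean}. Since $\mu_r\in\Lambda$, the left hand side gives, by \eqref{EqLinear},
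\[
(\mu_r-4\omega_r)(H)+2G(0)-2G(1)=-2\alpha_r(H).
\]
Thus $\alpha_r(H)=0$ for every $r$, which contradicts $H\neq0$.
\end{proof}

\begin{Cor}\label{CorKazhdan}
If $\mfg$ has rank at least two, then $K_0(N(B))\neq0$.
\end{Cor}

\begin{proof}
Let $e\in p\Phi_{\full}(B)p=C(\Omega)$ be the characteristic function of $\{\varepsilon\}$. In any representation, a vector $\eta$ in the range of $e$ satisfies $\langle\eta,b\eta\rangle=\varepsilon(b)\|\eta\|^2$ for all $b\in\mcB$. Hence $b\eta=\varepsilon(b)\eta$, and in particular $c_r\eta=\eta$.

The algebra $\Phi_{\red}(B)$ acts faithfully on $L^2\otimes L^2$. There $B$ acts through $\Delta$, that is, through a multiple of the representation of $A$ on $L^2$. By Lemma \ref{LemLevi}, $e$ acts as zero. So $e\in N(B)$, and the character $\varepsilon$ sends $[e]$ to $1\in K_0(\C)$.
\end{proof}

\section{The Baum--Connes conjecture for the dual of $U_q$}

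Let $\Gamma=\widehat{U_q}$. By Baaj--Skandalis duality \cite{BS93}, the functor $C\mapsto D=C\rtimes\Gamma$ is an equivalence from $KK^\Gamma$ to $KK^{U_q}$, and $D\rtimes U_q\cong C\otimes\Kc$. It takes the algebras induced from the trivial subgroup to the algebras with trivial coaction. By \cite[Section 5]{Mey08}, the localizing subcategory generated by the induced algebras is complementary to the subcategory of $KK$-contractible algebras. Consequently, (SBC) holds if and only if the algebras with trivial coaction generate $KK^{U_q}$ as a localizing subcategory.

\subsection{Failure of the strong conjecture}

\begin{Theorem}\label{TheoStrong}
Let $U$ be simple of rank at least two. Then $C_q(K\backslash U)$ does not belong to the localizing subcategory of $KK^{U_q}$ generated by the algebras with trivial coaction.
\end{Theorem}

\begin{proof}
By Proposition \ref{PropFunctor}, the functor $K_*\circ N$ vanishes on this subcategory. By Corollary \ref{CorKazhdan}, it does not vanish on $C_q(K\backslash U)$.
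\end{proof}

\begin{proof}[Proof of Theorem B]
Write $U=U'\times U''$ with $U'$ simple of rank at least two, and let $U''_q$ act trivially on $C_q(K\backslash U')$. Restriction to $U'_q$ is a triangulated functor which preserves direct sums and trivial coactions. So by Theorem \ref{TheoStrong}, this algebra is not in the localizing subcategory of $KK^{U_q}$ generated by the trivial coactions.
\end{proof}

\subsection{Toeplitz operators on the quantum flag manifold}

From now on $U$ is arbitrary, and weights in $\mcO$ are taken with respect to $\rhd$. Let $X=C(U_q/T)$ be the closure in $A$ of the elements of weight zero. It carries the \emph{left} coaction $\Delta$, and so in particular the action of $T$ by left translation.

\begin{Lem}\label{LemCells}
In $KK^T$ we have $X\cong\C^{|W|}$.
\end{Lem}

\begin{proof}
This is known, compare \cite{Yam13}. By \cite{NT12}, the algebra $X$ has a composition series with $|W|$ subquotients, each an algebra of compact operators. As $X$ has finite spectrum and $T$ is connected, the series is $T$-invariant. A continuous action of a torus on the compact operators comes from a unitary representation, so each subquotient is $KK^T$-equivalent to $\C$. The extensions are equivariantly semisplit, by nuclearity and averaging. They split in $KK^T$ because $KK^T_1(\C,\C)=0$.
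\end{proof}

For $\lambda\in P^+$, let $\mcH_\lambda\subseteq L^2$ be the space of lowest weight vectors of weight $-\lambda$, and let $\Pi_\lambda$ be the projection onto it. This space is a finite-dimensional subrepresentation of the left regular representation of $U_q$. Its character under left translation by $T$ is the Weyl character $\chi_\lambda$. We write $\lambda\to\infty$ if $(\lambda,\alpha_r)\to\infty$ for all $r$.

\begin{Lem}\label{LemToeplitz}
If $a\in\mcO$ has weight $\nu$, then $\|\Pi_{\lambda}a-a\Pi_{\lambda+\nu}\|\to0$ as $\lambda\to\infty$.
\end{Lem}

\begin{proof}
It suffices to prove that $\|(1-\Pi_\lambda)a\Pi_{\lambda+\nu}\|\to0$, since we can then apply this to $a^*$ as well.

Let $f\in\mcH_{\lambda+\nu}$. Then $af$ has weight $-\lambda$. It lies in the sum of the isotypic components with lowest weights $-\lambda-\gamma$, where $\gamma$ runs through a finite subset of $Q^+$ that depends only on $a$. The component with $\gamma=0$ is $\Pi_\lambda af$. Fix $\gamma\neq0$, and let $F_{\mathbf r}$ run through the words in the $F_r$ of weight $-\gamma$. As $F_r\rhd f=0$ for all $r$, the coproduct formula gives
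\[
F_{\mathbf r}\rhd(af)=q^{(\lambda+\nu,\gamma)}(F_{\mathbf r}\rhd a)f.
\]
The norm of this vector is $o(1)\|f\|$.

It is therefore enough to find $c>0$ such that, for large $\lambda$, each vector $w$ of weight $-\lambda$ in the irreducible module with unit lowest weight vector $\zeta$ of weight $-\lambda-\gamma$ satisfies
\[
\sum_{\mathbf r}\|F_{\mathbf r}w\|^2=\sum_{\mathbf r}|\langle F_{\mathbf r}^*\zeta,w\rangle|^2\geq c\|w\|^2.
\]
The vectors $F_{\mathbf r}^*\zeta$ span the weight space. So we need a lower bound for the non-zero eigenvalues of their Gram matrix. This matrix has rank at most $\dim U_q(\mathfrak n)_\gamma$, where $U_q(\mathfrak n)$ is the algebra generated by the $E_r$. It can be computed from the relations
\[
F_rF_s^*=q^{-(\alpha_r,\alpha_s)}\Big(F_s^*F_r+\delta_{rs}\frac{1-K_r^{-2}}{q_r^{-1}-q_r}\Big).
\]
As $\lambda\to\infty$, the operators $K_r^{-2}$ tend to zero on the weight spaces involved. Hence the Gram matrix converges, up to a non-zero factor, to the matrix of the standard bilinear form of $U_q(\mathfrak n)_\gamma$ on the monomials. That form is non-degenerate because $q$ is not a root of unity \cite[Chapter 8]{Jan96}. So the limit has rank $\dim U_q(\mathfrak n)_\gamma$, and the non-zero eigenvalues stay away from zero.
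\end{proof}

The maps
\[
\tau_\lambda:X\to\End(\mcH_\lambda),\qquad \tau_\lambda(a)=\Pi_\lambda a\Pi_\lambda,
\]
are unital, completely positive and equivariant. By Lemma \ref{LemToeplitz} they are asymptotically multiplicative.

Fix $\mu\in P$, and let $n$ range over the positive integers for which $n\rho+\mu$ is dominant. Then
\[
\mcT_\mu=\Big\{(a,(t_n))\in X\oplus\prod_n\End(\mcH_{n\rho+\mu})\ \Big|\ \|t_n-\tau_{n\rho+\mu}(a)\|\to0\Big\}
\]
is a separable C$^*$-algebra with a left coaction. It fits into an equivariantly semisplit extension
\begin{equation}\label{EqExt}
0\to J_\mu=\bigoplus_n\End(\mcH_{n\rho+\mu})\to\mcT_\mu\to X\to0.
\end{equation}
The evaluations $\mathrm{ev}_n:\mcT_\mu\to\End(\mcH_{n\rho+\mu})$ are equivariant $*$-homomorphisms. By Lemma \ref{LemCells}, and since $K_1^T(J_\mu)=0$, the extension \eqref{EqExt} has a splitting $s_\mu\in KK^T(X,\mcT_\mu)$. Using Morita equivalence, we regard
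\[
\partial_{\mu,n}=\mathrm{ev}_n\circ s_\mu
\]
as an element of $KK^T(X,\C)$.

We need one classical fact. Let $\chi:R(T)\to R(U)$ be the $R(U)$-linear map given by Weyl's character formula, so that $\chi(e^\lambda)=\chi_\lambda$ for dominant $\lambda$. Then $R(T)$ is a free $R(U)$-module with a basis of characters $e^{\nu_w}$, $w\in W$ \cite{Ste75}. Moreover, the pairing $(f,f')\mapsto\chi(ff')$ is perfect \cite[Section 1]{KL87}.

\begin{Prop}\label{PropIndex}
For all large $n$, the element $(\partial_{\nu_w,n})_{w\in W}\in KK^T(X,\C^{|W|})$ is invertible.
\end{Prop}

\begin{proof}
Given $\nu\in P$, choose a module $V$ with a unit vector $v$ of weight $\nu$. The column
\[
\iota=\sum_je_j\otimes u(e_j,v)\in V\otimes\mcO
\]
satisfies $\iota^*\iota=1$. It is invariant for the natural action of $T$ on $V$ combined with left translation on $\mcO$. So $\iota\iota^*\in\End(V)\otimes X$ defines a class $L_\nu\in K_0^T(X)$.

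By Lemma \ref{LemToeplitz},
\[
\|(\id\otimes\tau_\lambda)(\iota\iota^*)-\iota\,\Pi_{\lambda+\nu}\,\iota^*\|\to0.
\]
So for large $\lambda$, the operator $(\id\otimes\tau_\lambda)(\iota\iota^*)$ is close to an invariant projection in $\End(V\otimes\mcH_\lambda)$ whose range has character $\chi_{\lambda+\nu}$. These projections define a lift of $L_\nu$ to $K_0^T(\mcT_\mu)$. The lift differs from $s_\mu(L_\nu)$ by an element of $K_0^T(J_\mu)=\bigoplus_nR(T)$, which has finite support. Therefore
\[
\partial_{\mu,n}(L_\nu)=\chi_{n\rho+\mu+\nu}\qquad\textrm{for all large }n.
\]

It follows that for large $n$, the matrix $\big(\partial_{\nu_w,n}(L_{\nu_{w'}})\big)_{w,w'}$ is the matrix of a perfect pairing in the two bases $(e^{n\rho+\nu_w})_w$ and $(e^{\nu_{w'}})_{w'}$. It is thus invertible, and $(\partial_{\nu_w,n})_w$ has a right inverse. By Lemma \ref{LemCells}, we may view $(\partial_{\nu_w,n})_w$ as a square matrix over the commutative ring $R(T)$. Hence it is invertible.
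\end{proof}

\subsection{The conjecture with coefficients}

\begin{Theorem}\label{TheoCoeff}
Let $D$ be a $U_q$-algebra with $K_*(D\rtimes U_q)=0$. Then $K_*(D\rtimes T)=0$ and $K_*(D)=0$.
\end{Theorem}

\begin{proof}
Let $\mathbb V\in M(A\otimes\Kc)$ be the infinite multiple of the left regular corepresentation, with $(\Delta\otimes\id)\mathbb V=\mathbb V_{13}\mathbb V_{23}$. For a C$^*$-algebra $Y$ with a left coaction $\delta_Y$, we give $Y^s=Y\otimes\Kc$ the coaction
\[
\delta_{Y^s}(y)=\mathbb V_{13}^*(\delta_Y\otimes\id)(y)\mathbb V_{13}.
\]
Consider the cotensor product
\[
D\,\square\,Y^s=\{y\in D\otimes Y^s\mid(\delta\otimes\id)(y)=(\id\otimes\delta_{Y^s})(y)\}.
\]
It is a C$^*$-subalgebra of the cotensor product $D\,\square_T\,Y^s$, which is defined in the same way from the restricted coactions of $C(T)$. Put
\[
\Theta(Y)=K_*(D\,\square\,Y^s),\qquad\Theta^T(Y)=K_*(D\,\square_T\,Y^s).
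\]
The inclusion induces a map $j:\Theta(Y)\to\Theta^T(Y)$, natural for equivariant $*$-homomorphisms. We record three properties of these functors.

(i) The algebra $D\,\square_T\,Y^s$ is the fixed point algebra of a diagonal action of $T$ on $D\otimes Y\otimes\Kc$. So $\Theta^T(Y)=K_*^T(D\otimes Y)$. In particular, $\Theta^T$ is a functor on $KK^T$ which commutes with direct sums, and $\Theta^T(\C)=K_*(D\rtimes T)$.

(ii) The algebra $D\,\square\,\C^s$ is the fixed point algebra of the stabilization of $D$ by $\mathbb V$, which is $(D\rtimes U_q)\otimes\Kc$. Hence $\Theta(\C)=0$. Since $\mathbb V$ absorbs all finite-dimensional corepresentations, $\End(\mcH_\lambda)^s\cong\C^s$. So
\[
\Theta(\End(\mcH_\lambda))=0,\qquad \Theta(J_\mu)=0.
\]
The equivariant completely positive section of \eqref{EqExt} shows that this sequence remains exact under $Y\mapsto D\,\square\,Y^s$. Therefore $\Theta(\mcT_\mu)\to\Theta(X)$ is surjective.

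(iii) The counit $\varepsilon:X\to\C$ is $T$-equivariant, and $\varepsilon_*\circ j:\Theta(X)\to\Theta^T(\C)$ is an isomorphism. Indeed, conjugation by $\mathbb V$ turns the coaction on $A^s$ into $\Delta\otimes\id$. So $\id\otimes\varepsilon\otimes\id$ is an isomorphism $D\,\square\,A^s\to D\otimes\Kc$, with inverse
\[
y\mapsto\mathbb V_{23}(\delta\otimes\id)(y)\mathbb V_{23}^*.
\]
The element on the right is invariant under right translation by $T$ in its second leg exactly when $y\in D\,\square_T\,\C^s$.

Now let $x\in\Theta(X)$ and $\mu\in P$. By (ii), we can lift $x$ to $\widetilde x\in\Theta(\mcT_\mu)$. By (ii) and the naturality of $j$,
\[
\mathrm{ev}_n(j\widetilde x)=j(\mathrm{ev}_n\widetilde x)=0\qquad\textrm{for all }n.
\]
On the other hand, $j\widetilde x$ and $s_\mu(jx)$ both lift $jx$. Their difference comes from $\Theta^T(J_\mu)=\bigoplus_n\Theta^T(\C)$, so it is annihilated by $\mathrm{ev}_n$ for large $n$. Hence $\partial_{\mu,n}(jx)=0$ for all large $n$.

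Taking $\mu=\nu_w$ for $w\in W$, we get $jx=0$ from Proposition \ref{PropIndex}. By (iii), it follows that $K_*(D\rtimes T)=\Theta^T(\C)=0$. Finally, $D\otimes\Kc\cong(D\rtimes T)\rtimes P$ by Takai duality. Repeated use of the Pimsner--Voiculescu sequence gives $K_*(D)=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $C$ be a separable $\Gamma$-C$^*$-algebra which is $KK$-contractible, or merely satisfies $K_*(C)=0$. Then $D=C\rtimes\Gamma$ satisfies $K_*(D\rtimes U_q)=K_*(C)=0$. So $K_*(C\rtimes\Gamma)=0$ by Theorem \ref{TheoCoeff}.
\end{proof}

\section{Outlook and perspectives}

The dual of $U_q$ satisfies the Baum--Connes conjecture with coefficients. In higher rank, however, its equivariant Kasparov category detects the rigidity of the split real form, and this destroys the strong conjecture. The following questions are not settled by our arguments.

\begin{itemize}
\item Our counterexample uses the difference between $\Phi_{\full}$ and $\Phi_{\red}$. Does $K_*(D\rtimes U_q)=0$ imply $K_*(\Phi_{\red}(D))=0$? This would be a Connes--Kasparov theorem with coefficients for quantum real groups. Results with trivial coefficients are available for complex quantum groups \cite{MV19} and for quantum $SL(2,\R)$ \cite{GE26}.
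\item The classes $\partial_{\mu,n}$ are only $T$-equivariant. The proof of Theorem A therefore does not decide whether $C(U_q/T)$ is $KK^{U_q}$-equivalent to $\C^{|W|}$ for every $U$.
\item The quantum groups in Theorem B are not unimodular, and the phenomenon disappears at $q=1$. One may still hope for a Higson--Kasparov theorem for amenable quantum groups of Kac type, or for quantum groups with the central Haagerup property.
\end{itemize}

\end{document}
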